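# Quasi-transitive graphs with an excluded asymptotic minor are accessible and quasi-isometric to planar graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Georgakopoulos and Papasoglu that a connected, locally finite, quasi-transitive graph excludes some finite graph as an asymptotic minor if and only if it is quasi-isometric to a planar graph. In particular, every inaccessible such graph contains every finite graph as an asymptotic minor. A finitely generated group excludes an asymptotic minor exactly when it is virtually a free product of free and surface groups.

## 1. Introduction

Throughout, $X$ is a connected, locally finite, quasi-transitive graph. It is *accessible* if a bounded number of vertices suffices to separate any two of its ends [TW]. Hamann and Miraftab [HM] showed that this holds exactly when every process of splitting $X$ into tree amalgamations stops. Inaccessible graphs exist [Du], so one wants to know which geometric conditions rule them out.

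Accessibility is invariant under quasi-isometry, and the corresponding invariant notion of minor is the following [GP]. A *$K$-fat model* of a finite graph $J$ consists of connected sets $V_x$ for $x\in V(J)$ and $V_x$–$V_y$ paths $P_{xy}$ for $xy\in E(J)$. Any two of these must be at distance at least $K$, except for the incident pairs $V_x,P_{xy}$. The graph $J$ is an *asymptotic minor* if it has a $K$-fat model for every $K$.

Georgakopoulos and Papasoglu [GP, Conjecture 9.3] conjectured that $X$ excludes a finite asymptotic minor if and only if it is quasi-isometric to a planar graph. The best previous results are these.

- If $X$ excludes an ordinary minor, it is accessible [EGL] and quasi-isometric to a planar graph [EG].
- If $X$ is quasi-isometric to a planar graph, it is accessible (MacManus [M1]).
- The conjecture holds for Cayley graphs of finitely presented groups (MacManus [M2]).
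- If $X$ is quasi-isometric to a graph with no countable clique minor, it is quasi-isometric to a planar graph (MacManus [M3]). For general graphs, however, excluding a fat minor does not force a quasi-isometry to a graph with an excluded finite minor [AD].
- If $X$ is accessible and not quasi-isometric to a tree, the half-grid is an asymptotic minor of $X$ (Albrechtsen and Hamann [AH]).

We prove the conjecture in full.

**Theorem 1.1.** *The following are equivalent.*

1. *Some finite graph is not an asymptotic minor of $X$.*
2. *Neither $K_5$ nor $K_{3,3}$ is an asymptotic minor of $X$.*
3. *$X$ is quasi-isometric to a planar graph.*

**Corollary 1.2.** *If $X$ is inaccessible, then every finite graph is an asymptotic minor of $X$.*

**Corollary 1.3.** *A finitely generated group excludes a finite asymptotic minor if and only if it is virtually a free product of free and surface groups.*

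The fat minor conjecture of [GP] is false in general [DHIM], but it holds for quasi-transitive graphs.

**Corollary 1.4.** *A finite graph $J$ is not an asymptotic minor of $X$ if and only if $X$ is quasi-isometric to a graph with no $J$ minor.*

The implications $3\Rightarrow2\Rightarrow1$ follow from the quasi-isometry invariance of asymptotic minors. The task is to prove $1\Rightarrow3$.

**Outline and credits.** Section 3 constructs many far-apart rays near a geodesic, without assuming accessibility. Section 4 reduces the problem to one highly connected piece of $X$. Section 5 translates any finite part of that piece into a region without fat crossings, and Section 6 defines winding numbers there. Section 7 models the piece by a fat tree with chords. Section 8 uses the winding numbers to draw this model so that only nearby chords cross.

Several ingredients adapt known ideas.

- Overlapping bridges appear in the two-path coarse Menger theorem [A+, GP].
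- Lemma 2.2 is a metric version of Pym's linkage theorem; compare [DT].
- The pebble game on rays comes from [B+].
- The use of highly connected pieces follows [M1, M3].
- Translation into a flat region appears in [Th, M3].
- Coarse winding numbers were used by Bowditch [Bo].

## 2. Conventions and rerouting

We write $d$ for distance in $X$, $N_r(A)$ for the closed $r$-neighbourhood of $A$, and $B(x,r)=N_r(\{x\})$. The largest size of a ball of radius $r$ is $\operatorname{vol}(r)$. Paths may repeat vertices. A *ray* is a one-way infinite path that visits each vertex finitely often. A family of sets is *$\delta$-separated* if distinct members are at distance at least $\delta$.

By quasi-transitivity there is an increasing function $f$, with $f(r)>r$, that has the following property. If two vertices at distance $r+1$ from $x$ lie in the same component of $X-B(x,r)$, then they are joined by a path in $B(x,f(r))\setminus B(x,r)$. We call such a path a *bypass*.

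For an end $\omega$ and a finite set $B$, let $C(B,\omega)$ be the component of $X-B$ containing $\omega$. A set is *$s$-attached* to $\omega$ if it meets $C(B,\omega)$ for every ball $B$ of radius at most $s$. For such a ball, a connected $s$-attached set either lies in $C(B,\omega)$, or meets $B$ and has a vertex in $C(B,\omega)$ adjacent to $B$.

A ray $p_0p_1\dots$ is *normal* to a finite set $A$ if $d(p_i,A)=i$ for all $i$. Shortest paths from $A$ to the vertices of an $\omega$-ray have a subsequential limit, which is an $\omega$-ray normal to $A$.

A *$\lambda$-rung* of a family of sets is a path that joins two members and is at distance at least $\lambda$ from all the others.

**Lemma 2.1.** *Split a $3\lambda$-separated family into two classes, and let $W$ be a path joining members of different classes. Then $N_\lambda(W)$ contains a $\lambda$-rung joining members of different classes.*

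*Proof.* List the visits of $W$ to the $\lambda$-neighbourhoods of the members. Two consecutive visits belong to different classes. Take the subpath between them and extend it by shortest paths to those two members. ∎

**Lemma 2.2.** *Let $O$ be a set, let $P_1,\dots,P_k$ be finite paths or rays, and let $Q_1,\dots,Q_n$ be rays. Suppose that $\{O,P_1,\dots,P_k\}$ and $\{O,Q_1,\dots,Q_n\}$ are $3\lambda$-separated. Suppose also that, for all $i,j$, either $Q_j$ shares a tail with $P_i$ or $Q_j\cap N_\lambda(P_i)$ is finite. Then there is a finite sequence of $k$-tuples, starting with $(P_1,\dots,P_k)$, such that:*

1. *The $i$th entry is always either $P_i$, or an initial segment of $P_i$ followed by a path of length at most $\lambda$ and a tail of some $Q_j$.*
2. *Each tuple, together with $O$, is $\lambda$-separated, and consecutive tuples differ in one entry.*
3. *Each $Q_j$ either shares a tail with an entry of the last tuple or is at distance greater than $\lambda$ from all its entries.*

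*Proof.* We maintain initial segments $P_i^-$ of the $P_i$ and a partial matching of them to the $Q_j$. At the start, if $P_i$ shares a tail with $Q_j$, match them and let $P_i^-$ end in that tail. Otherwise let $P_i^-=P_i$.

Suppose an unmatched $Q_j$ comes within $\lambda$ of $\bigcup_iP_i^-$. Let $q$ be its last vertex that does so, say $d(q,P_i^-)\le\lambda$. Shorten $P_i^-$ to end within $\lambda$ of $q$. Continue it by a shortest path to $q$ and then along $Q_j$. Match $i$ with $j$, releasing any previous partner of $i$.

The new tail is at distance at least $\lambda$ from the other initial segments, and these only shrink later. The connecting path lies within $\lambda$ of both $P_i$ and $Q_j$. Hence (2) holds.

No vertex is within $\lambda$ of two of the $Q_j$. So whenever an index is matched again, its finite initial segment becomes strictly shorter. The process therefore stops, and then (3) holds. ∎

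## 3. Many far-apart rays

**Theorem 3.1.** *For all positive integers $n,\delta$ there are $s=s(n,\delta)$ and $F=F(n,\delta)$ with the following property. Let $A$ be finite, connected and $s$-attached to an end $\omega$. Let $P=p_0p_1\dots$ be an $\omega$-ray normal to $A$. Then $N_F(P)$ contains $n$ rays that start in $A$ and are $\delta$-separated.*

These rays belong to $\omega$, since they lie in $N_F(P)$.

*Proof.* Put $\pi(x)=d(x,A)$ and $h(x)=d(x,P)$. Then
$$d(x,p_{\pi(x)})\le 2h(x).\tag{3.1}$$
We prove by induction on $n$ that the rays can also be chosen *$F$-monotone*, meaning that $\pi(y)\ge\pi(x)-F$ whenever $y$ follows $x$. For $n=1$, take $P$.

For the step to $n+1$, take rays $Q_1,\dots,Q_n$ for the parameters $(n,100\delta)$. Call them *strands* and let $Q$ be their union. Let $F=F(n,100\delta)$, where we may assume $F\ge100\delta$. Put
$$\rho=10F,\qquad m=3300n\rho,\qquad r=m+2\rho,\qquad s(n+1,\delta)=\max\{r,s(n,100\delta)\}.$$
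Let $G$ be the subgraph induced by $\{h\ge\rho\}$, and call a vertex *low* if $h=\rho$. In this proof, "bounded" means bounded in terms of $X,n,\delta$.

**Step 1: bridges.** For an integer $k\ge0$, the $k$th *window* is $[(k-1)m,(k+1)m]$. Since $A$ is $r$-attached, there is a bypass of $B(p_{km},r)$ from $A\cup\{p_0,\dots,p_{km}\}$ to $p_{km+r+1}$. By (3.1), each of its vertices with $h\le\rho$ has $\pi$ outside the window.

Take a minimal subpath from $A\cup\{h\le\rho,\ \pi<(k-1)m\}$ to $\{h\le\rho,\ \pi>(k+1)m\}$. Its interior is nonempty and has $h>\rho$, so the subpath lies in $G$.

Let $W^j$ be the $j$-neighbourhood of this subpath in the graph $G$. Let $w_j$ be the length of the smallest interval containing the $\pi$-values of the low vertices of $W^j$. Since $w_j\le2f(r)+2j$, the quantity $w_j-3j$ attains its maximum at some $j\le2f(r)$. Put $W=W^j$ for this $j$. Then $W\subseteq B(p_{km},3f(r))$.

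The *span* of $W$ is the interval just described, with its left endpoint replaced by $-\infty$ if $W$ meets $A$. It contains the $k$th window. By the choice of $j$:

(3.2) If a path of length $g$ in $G$ joins $W$ to a low vertex $x$, then $\pi(x)$ is within $3g$ of the span of $W$.

**Step 2: zones.** Fix a large $k_0$. Choose a minimal family of these sets such that each window with $k\le k_0$ lies in one of their spans. Number them $W_1,W_2,\dots$, with spans $[a_i,b_i]$, so that both sequences of endpoints increase. Only $a_1$ equals $-\infty$.

Each span contains a window, with index $k_i$ say, that lies in no other chosen span. The $k_i$ increase. For $j\ge i+2$ we have $a_j>(k_{j-1}-1)m$ and $b_i<(k_{i+1}+1)m$. Hence
$$a_j-b_i>(j-i-4)m.\tag{3.3}$$

Each interval $[km,(k+1)m]$ with $-1\le k\le k_0$ therefore meets at most five spans. Choose in it a subinterval of length $m/11$ with no $a_i$ or $b_i$ in its interior, and call the middle third a *zone*. A zone has length $100n\rho$. It is at distance at least $100\rho$ from all $a_i$, all $b_i$ and all other zones.

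**Step 3: shortcuts.** In $W_i$ choose a path from a low vertex with $\pi=a_i$ to a low vertex with $\pi=b_i$. For $i=1$, start in $A$ instead. Extend each end, other than that start in $A$, by a shortest path to $Q$. By (3.1), each extension has length between $9F$ and $3\rho$.

Call the resulting path $\beta_i$. The $25\delta$ edges of an extension nearest to $Q$ form a *foot*. The rest of $\beta_i$ is its *core* $\beta_i^\circ$, so $d(\beta_i^\circ,Q)\ge25\delta$.

For $i<j$, a *shortcut* from $i$ to $j$ is a path from $\beta_i^\circ$ to $\beta_j^\circ$ of length $g\le2\delta(j-i)$. The cores have bounded diameter, so (3.3) bounds $j-i$ and hence $g$.

Suppose a shortcut has a vertex with $h\le\rho$. The first such vertex has $\pi\le b_i+3g+3\rho$. This follows from (3.2) if the shortcut starts in $W_i$, and is immediate if it starts on an extension. Likewise the last such vertex has $\pi\ge a_j-3g-3\rho$. Thus $a_j-b_i\le7g+6\rho$, and (3.3) forces $j-i\le4$.

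So every shortcut either lies in $G$ or has length at most $8\delta$. Consequently:

(3.4) Cores and shortcuts are at distance at least $17\delta$ from $Q$. If a vertex of a shortcut or of some $\beta_i$ has $h<\rho-8\delta$, its $\pi$-value is within $4\rho$ of an endpoint of a span.

**Step 4: merging.** Call an interval $[i,j]$ of indices *linked* if there is an increasing sequence from $i$ to $j$ whose consecutive terms are joined by shortcuts. Singletons are linked. Partition the indices into as few linked intervals as possible.

For each part $[i,j]$, follow the cores and shortcuts of such a sequence. This gives a *merged path* from the first vertex of $\beta_i$ to the last vertex of $\beta_j$, which uses feet only at its ends. Its span is $[a_i,b_j]$. We claim:

(3.5) If $x,y$ lie on different merged paths and $d(x,y)<\delta$, then both lie on feet.

Let $j$ be the last index of the part for $x$, and $j'$ the first index of the part for $y$. We may assume $j<j'$. The function $e(z)=\max\{0,25\delta-d(z,Q)\}$ is $1$-Lipschitz and vanishes on cores.

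If $x$ is not on a foot, then some term $i$ of its sequence satisfies
$$d(\beta_i^\circ,x)+e(x)\le2\delta(j-i).$$
Indeed, take the core containing $x$, or the core where the shortcut containing $x$ starts. The remainder of that shortcut has length at least $e(x)$. If instead $x$ is on a foot of $\beta_i$, then $d(\beta_i^\circ,x)\le e(x)$.

The symmetric statements hold for $y$, with a term $i'$ and the bound $2\delta(i'-j')$. Also $|e(x)-e(y)|<\delta$. So, unless both vertices lie on feet,
$$d(\beta_i^\circ,\beta_{i'}^\circ)\le2\delta(j-i)+2\delta(i'-j')+2\delta\le2\delta(i'-i).$$
This gives a shortcut from $i$ to $i'$. The two parts and those between them then form one linked interval, contrary to minimality. This proves (3.5).

**Step 5: one more path.** Any two consecutive zones lie in a window, and hence in the span of a merged path. Choose a minimal family of merged paths with this property, say $\gamma_1,\dots,\gamma_q$ from left to right. Then $\gamma_1$ starts in $A$.

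Let $\zeta_j$ be the last zone in the span of $\gamma_j$. For $j<q$, this zone lies in the span of $\gamma_{j+1}$. By minimality it does not lie in the span of $\gamma_{j+2}$. In terms of $\pi$, therefore:

- $\gamma_{j+1}$ starts before $\zeta_j$, and after $\zeta_{j-1}$ if $j>1$;
- $\gamma_j$ ends between $\zeta_j$ and the next zone.

Send one traveller along $\gamma_1$ and one along each strand. At the start of $\gamma_{j+1}$, the traveller on that strand leaves along $\gamma_{j+1}$, so the strand becomes vacant. Inside $\zeta_j$ we move the vacancy to the strand on which $\gamma_j$ ends. The traveller arriving along $\gamma_j$ then takes that strand. If $\gamma_{j+2}$ starts on the same strand, this traveller goes directly to its start, moving backwards if necessary. We omit the last foot of $\gamma_q$.

To move the vacancy, choose integers $c_1<\dots<c_{n-1}$ in $\zeta_j$, spaced $10\rho$ apart. Every strand meets $B(p_{c_l},2F)$, by (3.1). By Lemma 2.1, each nontrivial bipartition of the strands is crossed by a $\delta$-rung in $B(p_{c_l},3F)$. A traveller crossing such a rung to the vacant strand transfers the vacancy. So the set of strands that can be made vacant grows at each $c_l$ until it contains them all.

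The $n+1$ routes are $\delta$-separated, for the following reasons.

- By (3.4) and (3.5), the parts of merged paths outside their feet are $\delta$-far from the strands and from other merged paths.
- Rungs are $\delta$-far from merged paths by (3.4), and from one another and from nonincident strands by construction.
- A foot is at distance at least $50\delta$ from other strands and from their feet.
- Two stretches of one strand used by different travellers are separated by a vacant stretch across which $\pi$ increases by at least $9\rho$. By $F$-monotonicity they are $\delta$-far apart, even with their incident feet and rungs included.

On each $\beta_i$, the function $\pi$ is within a bounded amount of $b_i$, and shortcuts have bounded length. Each traveller passes the zones in order, and a backward stretch joins points whose $\pi$-values differ by at most $3m$. So the routes lie in $N_{F'}(P)$ and are $F'$-monotone, for a bounded $F'$ independent of $k_0$.

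Erase loops and let $k_0\to\infty$. By local finiteness, a subsequence converges to $n+1$ rays with the required properties. ∎

## 4. Reduction to one piece

From now on, $X$ has no $K$-fat model of $K_t$. Fix the following constants, which depend only on $X$ and $K$. Let $s_1=s(9,180K)$, and let $\eta\ge10s_1+200K$ be a multiple of $108$. Put
$$D=4\eta,\qquad D'=f(D)+2D,\qquad \chi=\operatorname{vol}(D'+2D).$$
Let $r_0=10D$ and $r_{i+1}=f(r_i)$. Finally, put
$$r_*=r_{2\chi},\qquad M=4r_*,\qquad \delta_0=M+5\eta,\qquad s_*=\max\{s_1,r_*,s(9,9\delta_0)\}.$$

We use the following theorem ([DD, Theorem II.2.20], [TW, Section 7]).

**Structure tree theorem.** *For every $n$ there are a tree $\mathcal T$, on which $\operatorname{Aut}(X)$ acts with finitely many edge orbits, and an equivariant map $\varphi:V(X)\to V(\mathcal T)$ with the following property. Call the preimage of a component of $\mathcal T-e$ a side of $e$. Every side is nonempty and has at most $n$ boundary edges. Every vertex set with at most $n$ boundary edges is a finite Boolean combination of sides.*

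Apply it with $n=\operatorname{vol}(1)\operatorname{vol}(s_*)$. For an edge $e$ of $\mathcal T$, let $Z_e$ be the set of endpoints of the edges between its two sides. Let $c\ge1$ bound the diameters of these sets. For a vertex $v$ of $\mathcal T$, put
$$Z_v=\varphi^{-1}(v)\cup\bigcup_{e\ni v}Z_e.$$
These sets have three properties.

- **(Z1)** The stabiliser of $v$ has finitely many orbits on $Z_v$.
- **(Z2)** The neighbourhood of each component of $X-Z_v$ has diameter at most $c$.
- **(Z3)** If $Z_v$ is infinite and $B$ is a ball of radius at most $s_*$, then one component of $X-B$ contains all but finitely many vertices of $Z_v$.

Property (Z1) follows from equivariance and the finiteness of the numbers of orbits. For $e\ni v$, the side of $e$ away from $v$ meets $Z_v$ only in $Z_e$. Each component of $X-Z_v$ lies in such a side and has its neighbours in $Z_e$, which gives (Z2). It also follows that every side meets $Z_v$ in a finite or cofinite set. The same then holds for each of the finitely many components of $X-B$, which gives (Z3).

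**Lemma 4.1.** *If every $Z_v$, with the metric $d$, is quasi-isometric to a planar graph, then so is $X$.*

*Proof.* Form a graph $X_v$ on $Z_v$ by joining vertices at distance at most $c$. By (Z2), its metric is bi-Lipschitz equivalent to $d$. Take the disjoint union of the $X_v$. For each edge $e=vw$ of $\mathcal T$, choose a vertex of $Z_e$ and join its copies in $X_v$ and $X_w$.

The projection of this graph onto $X$ is Lipschitz. A vertex $x$ lies in $Z_v$ exactly when $v$ lies on the path from $\varphi(x)$ to $\varphi(y)$ for some $y\in B(x,1)$. These paths have bounded length, and $x\in Z_e$ for each of their edges $e$. So the copies of $x$ are at bounded distance from one another. Adjacent vertices of $X$ lie in a common $Z_v$. Hence the projection is a quasi-isometry.

There are finitely many isomorphism types of $X_v$, so we may replace the $X_v$ by planar graphs with uniform quasi-isometry constants. Planar graphs joined by single edges in the pattern of a tree form a planar graph. Here and below we use that a countable graph is planar if all its finite subgraphs are [DS]. ∎

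Fix an infinite $Z=Z_v$, and let $\Gamma$ be the stabiliser of $v$. Geodesics between vertices of $Z$ lie in $N_c(Z)$. So $N_c(Z)$ induces a connected quasi-transitive graph quasi-isometric to $Z$. If no end of this graph contains infinitely many disjoint rays, it is quasi-isometric to a tree [KM, Theorem 5.5].

We may therefore fix an end $\omega$ of $X$ with infinitely many disjoint rays in $N_c(Z)$. "Attached" will refer to this end. Each component of $X-Z$ has a finite neighbourhood and meets $N_c(Z)$ in a finite set. Hence every $\omega$-ray meets $Z$ infinitely often.

Put $Z^+=N_{2c+r_*}(Z)$. There is $\kappa\ge2M$ such that
$$Z^+\setminus B(x,\kappa)\subseteq C(B(x,r),\omega)\qquad\text{for all $x$ and all $r\le s_*$.}\tag{4.1}$$
Indeed, by (Z3) one component of $X-B(x,r)$ contains almost all of $Z^+$, and it must contain $\omega$. If the ball misses the connected set $Z^+$, there are no exceptional vertices. The remaining balls fall into finitely many $\Gamma$-orbits.

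Put $L=\operatorname{vol}(\kappa)+1$, and call a set *large* if it contains at least $L$ vertices of $Z^+$. Largeness is $\Gamma$-invariant. By (4.1), large sets are $s_*$-attached.

## 5. A region without fat crossings

### The pebble game

Let $\mathcal S$ be a finite $\lambda$-separated family of $\omega$-rays. Two of them are *$\lambda$-adjacent* if, outside every finite set, they are joined by a $\lambda$-rung of $\mathcal S$. If $\mathcal S$ is $3\lambda$-separated, the adjacency graph is connected by Lemma 2.1.

Place pebbles on distinct rays. A move takes a pebble to an adjacent unoccupied ray. We realise the moves in $X$ as follows.

Each pebble has a finite connected *trail*, and a reserved tail of its current ray that starts in the trail. For a move, choose a rung starting on the reserved tail. Choose it so far out that both it and the new tail are at distance at least $\lambda$ from all finite sets used so far. Extend the trail along the old tail and across the rung. The sets formed by each trail and its reserved tail remain $\lambda$-separated.

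When two pebbles are adjacent, we can join their trails by a far-out rung in the same way. Suppose $\lambda\ge K$. A play with $t$ pebbles in which each pair is adjacent at some time would then give a $K$-fat model of $K_t$. This has two consequences.

- **(P1)** No ray has $t$ neighbours. Otherwise, put the pebbles on the neighbours and move each in turn to the centre and back.
- **(P2)** The middle vertex of a path on $2t+1$ rays has no neighbour outside the path. Otherwise, that neighbour serves as a siding, and any two consecutive pebbles on the path can be exchanged.

We also use the elementary fact that unlabelled pebbles on a connected graph can be moved to any vertex set of the same size.

### Columns and fans

Put $N=1000+t$. The next proposition provides a set $O$ and rays $R_j$ for $|j|\le N$, called *columns*. The column $R_j$ is *special* if $9\mid j$ and $|j|\le N-4$.

A *$\delta$-fan from $A$* is a family of rays that start in $A$, that each share a tail with a column, and that together with $O$ are $\delta$-separated. We order its rays by their columns.

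A *cross* is a pair of connected sets $E,E'$ such that $\{E,E',O\}$ is $K$-separated and, for some $i<j<k<l$:

- $E$ is the union of a finite set with tails of $R_i$ and $R_k$;
- $E'$ is the union of a finite set with tails of $R_j$ and $R_l$.

**Proposition 5.1.** *For every finite set $Y$ there are $g\in\Gamma$, a set $O$ and $\delta_0$-separated columns with the following properties.*

1. *The set $gY$ and a tail of each column are at distance at least $\delta_0$ from $O$.*
2. *Outside any finite set, consecutive columns are joined by a $\delta_0$-rung of the family consisting of $O$ and the columns.*
3. *There is no cross.*
4. *If $K\le\delta\le\delta_0$ and $A\subseteq gY$ is connected and $s(9,9\delta)$-attached, then there is a $\delta$-fan from $A$ with nine rays, all ending in special columns.*

A *row* is a path across consecutive rays made of such rungs and of segments of the rays. Rows exist outside every finite set.

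*Proof.* By (Z1), there is $a$ such that each ball $B(x,a)$ with $x\in Z$ contains a $\Gamma$-translate of $Y$. Put $\Lambda=a+10\delta_0$.

A set meeting more than $\operatorname{vol}(s)$ disjoint $\omega$-rays is $s$-attached. So Theorem 3.1 gives arbitrarily many $3\Lambda$-separated $\omega$-rays in a bounded neighbourhood $N_F(P)$ of a geodesic $\omega$-ray $P=p_0p_1\dots$.

Their $\Lambda$-adjacency graph is connected and has degrees less than $t$, by (P1). With enough rays it contains a path $R_{-N-t},\dots,R_{N+t}$. Keep only these rays, and call those with $|j|>N$ *outer*. Let $O$ be the union of $B(p_0,r)$ and the outer rays, for a large $r$. Property (2) holds for every $r$.

*For large $r$ there is no cross.* Suppose crosses exist for arbitrarily large $r$. We show how to exchange any two consecutive pebbles, out of $t$ standing on our path of rays.

Park the first of the two, and all pebbles to its left, on the left outer rays. Park the others on the right outer rays. Take a cross far from all finite sets used so far. Send the two pebbles along rows to $R_i$ and $R_l$ respectively, far beyond the finite parts of the cross. Extend their trails through $E$ and $E'$, and reserve the tails of $R_k$ and $R_j$.

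The two pebbles have changed order, and $K$-separation is preserved. Repeating this gives a $K$-fat model of $K_t$, a contradiction. So (3) holds.

For large $r$ we also have:

(5.1) No path outside $B(p_0,r)$ joins $R_0$ to an outer ray while staying at distance at least $K$ from all but at most $100$ columns.

Otherwise, the same outer ray and the same exceptional columns occur for arbitrarily large $r$. Choose $t$ nonexceptional columns on each side of $R_0$. Together with $R_0$ and that outer ray, they violate (P2). Fix $r$ so that (3) and (5.1) hold.

Choose $x\in R_0\cap Z$ far out, and $g\in\Gamma$ with $gY\subseteq B(x,a)$. Then (1) holds. It remains to prove (4).

Let $P'$ be a limit of shortest paths from $A$ to the $p_i$. Choose $j$ with $d(x,p_j)\le F$. For $i\ge j$ we have $d(A,p_i)\le a+F+i-j$. Hence $d(p_0,P')\ge j-a-F$, which tends to infinity with $x$. Theorem 3.1 gives nine $9\delta$-separated rays $P_1,\dots,P_9$ from $A$ in a bounded neighbourhood of $P'$.

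We now use a device of Halin [Hal]. While some unmarked $P_i$ comes within $3\delta$ of fewer than nine remaining columns, mark it and discard those columns. At most $72$ columns are discarded. Truncate each unmarked $P_i$ to a finite path that still comes within $3\delta$ of nine remaining columns.

Apply Lemma 2.2 to these paths and the remaining columns, with $\lambda=3\delta$ and with the empty set in place of $O$. By part (3) of the lemma, every truncated path acquires a tail. We obtain nine $\omega$-rays $S_i$ from $A$ which, together with all but at most $81$ columns, are $3\delta$-separated. Call those columns *free*. If $x$ is far enough out, the $S_i$ avoid $B(p_0,r+10\delta_0)$, for all choices of $A$ and $\delta$.

Each $S_i$ can be reached from $R_0$ inside $B(x,a)$. By (5.1), it is therefore at distance at least $3\delta$ from the outer rays. Consider the family formed by the $S_i$, the free columns and the outer rays. Its $\delta$-adjacency graph is connected. By (5.1) again, no $S_i$ is adjacent to an outer ray.

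After deleting the outer rays, each $S_i$ is thus still connected to a free column. The free columns also remain connected to one another, by Lemma 2.1 applied to rows between them. So we can move nine pebbles from the $S_i$ to nine free special columns without using outer rays. Their routes form the required fan. ∎

## 6. Winding numbers

Fix $O$ and columns as in Proposition 5.1. Let $A$ be finite and connected, with $d(A,O)\ge K$, and put
$$X_A=X-N_{4K}(A\cup O).$$
Let $S_1,\dots,S_k$ be a $3K$-fan from $A$ with $k\ge4$. Let $S_i^\circ$ be the tail of $S_i$ after its last visit to $N_K(A)$. For a path in $X_A$, record the indices of the disjoint sets $N_K(S_i^\circ)$ in the order in which it visits them.

*Consecutive distinct indices are adjacent modulo $k$.* Suppose instead that $i,j$ occur consecutively and are not adjacent. Choose $i',j'$ that separate them cyclically. Form $E$ from $S_i^\circ$, $S_j^\circ$, the subpath between the two visits, and two connecting paths of length at most $K$. Form $E'$ from $A$, $S_{i'}^\circ$, $S_{j'}^\circ$, and paths of length $K+1$ from $A$ to the starts of these two tails. Then $E,E'$ is a cross, a contradiction.

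A closed path in $X_A$ thus determines a closed walk on the $k$-cycle. Call the winding number of that walk the *degree* of the path for the fan. Passing to a subfan with at least four rays does not change the degree.

Call $A$ a *source* if it has a $20K$-fan with nine rays. Every finite connected superset of a source at distance at least $K$ from $O$ is again a source. A *cochain* is an antisymmetric real function on directed edges, evaluated on paths by summation.

**Lemma 6.1.** *Let $A$ be a source.*

1. *All $9K$-fans from $A$ with nine rays give the same degree $\theta_A(z)$ to each closed path $z$ in $X_A$.*
2. *The function $\theta_A$ is given by a cochain on $X_A$.*
3. *If $A'\supseteq A$ is a source, then $\theta_A=\theta_{A'}$ on closed paths in $X_{A'}$.*

*Proof.* (1) Apply Lemma 2.2, with $\lambda=3K$, to five rays of one fan and all nine rays of the other. Each tuple is a $3K$-fan. Consecutive tuples share four rays, so they give the same degree. The last tuple forms a $3K$-fan together with four unused rays of the second fan. Its degree is therefore that of the second fan.

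(2) Label the vertices of $X_A$ in $N_K(S_i^\circ)$ by $i$. Each component of the unlabelled part is adjacent to at most two labels, and these are cyclically consecutive. Give the component one of them, or any label if there are none. The result maps $X_A$ to the $k$-cycle, sending edges to edges or vertices. Pull back the cochain with value $1/k$ on each positively directed edge.

(3) Adding vertices one at a time, we may assume that $A'\setminus A$ is a single vertex. Take a $20K$-fan from $A$ with nine rays, and form its tails $S_i^\circ$ relative to $A'$. Prefix each tail by a shortest path from $A$, of length at most $K+2$.

This is a $9K$-fan from both $A$ and $A'$. The added vertices lie within $K+1$ of $A$, so their $K$-neighbourhoods miss $X_{A'}$. A closed path in $X_{A'}$ therefore records the same indices relative to $A$ and to $A'$. ∎

## 7. A fat tree with chords

This section does not use the columns.

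**Lemma 7.1.** *There is a $D$-separated sequence of connected sets $U_0,U_1,\ldots\subseteq Z^+$, called blobs, with the following properties.*

1. *Each blob has diameter at most $M$ and is $D$-attached.*
2. *Each blob other than $U_0$ has $2\chi$ vertices at distance exactly $D$ from the union of the earlier blobs.*
3. *Every vertex of $Z$ is within $2\kappa$ of a blob.*

*Proof.* Take a very long geodesic between two vertices of $Z$. Let $U_0$ be a middle segment of length $M$, with midpoint $p$, such that both remaining parts are large. A ball of radius $r_*$ cannot meet both of these parts, even with the endpoints of $U_0$ included. So $U_0$ is $r_*$-attached.

Let $\mathcal U$ be the union of the blobs built so far. Inductively, $N_D(\mathcal U)$ is connected. Suppose $x\in Z$ has $d(x,\mathcal U)>2\kappa$. On a geodesic $[x,p]$, let $y$ be the first vertex at distance $D$ from $\mathcal U$. The next blob $U$ is the component containing $y$ of the subgraph induced by
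$$\{z\in B(y,r_*):d(z,\mathcal U)\ge D\}.$$
By (Z2), the geodesic lies in $N_{2c}(Z)$, so $U\subseteq Z^+$.

For (2), let $0\le i<2\chi$ and $B=B(y,r_i)$. By (4.1), the vertex of $[x,y]$ at distance $r_i+1$ from $y$ lies in $C(B,\omega)$. The connected set $N_D(\mathcal U)$ contains $y$ and $U_0$, so it also has a vertex in $C(B,\omega)$ adjacent to $B$. Follow a bypass from the first of these vertices to the second. Its first vertex in $N_D(\mathcal U)$ lies in $U$ and is at distance exactly $D$ from $\mathcal U$. This vertex lies in $B(y,r_{i+1})\setminus B(y,r_i)$, so different $i$ give different vertices.

For (1), let $B=B(b,D)$. There are two cases.

- Suppose $d(b,[y,p])>2D$. Then $B$ misses $[y,p]$ and at least one half of the original long geodesic. That half is large, so $y\in C(B,\omega)$.
- Otherwise, let $y^-\in U$ be the vertex $10D$ steps before $y$ on $[x,p]$. Then $B$ misses $[x,y^-]$, and $d(b,x)>\kappa$. So $y^-\in C(B,\omega)$.

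For a fixed $x$ and geodesic, each new blob moves $y$ closer to $x$. After finitely many steps, $d(x,\mathcal U)\le2\kappa$. Treat the vertices of $Z$ in turn to obtain (3). ∎

For each blob other than $U_0$, take $2\chi$ geodesics of length $D$ from distinct vertices of that blob to earlier blobs. Say that two of these candidates conflict if their distance is less than $D'$. Each candidate conflicts with at most $\chi$ others.

Haxell's theorem [Hax] states that a finite graph of maximum degree at most $\chi$, partitioned into classes of size at least $2\chi$, has an independent set meeting every class. By this theorem and compactness, we can select one candidate per blob so that the selected paths are $D'$-separated. Call them *links*. They define a tree $T$ of bounded degree whose vertices are the blobs.

Call a path $J$ between distinct blobs *clean* if:

- for $0\le i\le\eta$, its vertex $i$ steps from either end is at distance $i$ from the blob at that end;
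- all other distances from vertices of $J$ to blobs are at least $\eta$.

Links are clean, since they have length $D$ and the blobs are $D$-separated.

Given $\ell$, form a graph $H\supseteq T$ as follows. Add an edge $uv$, called a *chord*, whenever $d_T(u,v)\ge3L$ and $U_u,U_v$ are joined by a clean path of length at most $\ell$ at distance at least $\eta$ from all links. For each chord $e$, fix such a path $J_e$. For $e\in E(T)$, let $J_e$ be its link. The graph $H$ has bounded degree.

**Lemma 7.2.** *For large $\ell$, sending each blob to a nearest vertex of $Z$ is a quasi-isometry $H\to Z$.*

*Proof.* The map is Lipschitz and has coarsely dense image. By (Z2) and Lemma 7.1(3), it suffices to bound $d_H(u,v)$ whenever $d(U_u,U_v)\le4\kappa+3c+r_*$.

Consider the balls of radius $D$ about the midpoints of the links. They are disjoint and nonadjacent, and a bypass of one avoids all the others. A vertex is *behind* such a ball $B$ if it lies in neither $B$ nor $C(B,\omega)$. It is *good* if it lies in $C(B,\omega)$ for every such ball.

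We claim that every blob $U$ has a good vertex. Since $U$ is connected and $D$-attached, it has vertices outside all the balls. By (4.1), each is behind only finitely many balls. Choose one, $y$, behind as few as possible.

Suppose $y$ is behind $B$. Then $U$ has a vertex $y'\in C(B,\omega)$ adjacent to $B$. If $y'$ is behind another ball $B'$, then so is $B$. Every $\omega$-ray from $y$ meets $B$, so $y$ is behind $B'$ too. Thus $y'$ is behind fewer balls than $y$, a contradiction. This proves the claim.

Join good vertices of $U_u$ and $U_v$ by a geodesic. For each ball that it meets, in turn, replace the part from the first entry to the last exit by a bypass. This is possible because both ends of the path are good. We obtain a path that avoids all the balls, of length at most some constant $\ell_0$.

List its visits to the $\eta$-neighbourhoods of the blobs. Consecutive visits to different blobs give a clean path of length at most $\ell_0+2\eta$. Its distance from the links is at least $D/2-\eta=\eta$. Take $\ell\ge\ell_0+2\eta$. The two blobs are then joined by a chord or are within $3L$ in $T$. Hence $d_H(u,v)\le3L\ell_0$. ∎

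Fix such an $\ell$. Call chords $e,e'$ *distant* if $d(J_e,J_{e'})>2L(M+D)$. In that case the paths representing the edges of $T+e+e'$ are $\eta$-separated. Moreover, any two of the four ends of $e,e'$ are at distance at least $2L$ in $T$.

## 8. Drawing the model

A *rotation system* assigns to each vertex of $H$ a cyclic order of its half-edges. It induces a cyclic order on the ends of the chords: embed a finite subtree of $T$ with these rotations and walk around it.

**Proposition 8.1.** *There is a rotation system in which the ends of distant chords never alternate.*

*Proof.* By compactness, it suffices to treat a finite set $E_0$ of chords. Write $C_e$ for the cycle in $T+e$. Only the rotations at vertices $u$ on the cycles $C_e$, $e\in E_0$, matter.

**Stems and legs.** For a half-edge $\alpha$ at $u$, its *stem* $\sigma_\alpha$ consists of the first $\eta$ edges of its path, starting in $U_u$.

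A tree half-edge at $u$ is *major* if it leads to a component of $T-u$ with at least $L$ vertices. A half-edge is *minor* if it belongs to a chord of $E_0$, or if it is a tree half-edge leading to a smaller component that contains an end of such a chord. A set of major and minor half-edges at $u$ is *compatible* if at most one is minor.

For a compatible triple, we find three disjoint routes out of $u$, each visiting at least $L$ vertices.

- For a minor half-edge, proceed to a chord and cross it. We are then at distance more than $2L$ from $u$ in $T$. Follow $L$ vertices of the tree path back towards $u$.
- If a major half-edge begins that tree path from $u$, use the first $L$ vertices after $u$.
- For any other major half-edge, visit $L$ vertices in its own component of $T-u$.

Realise these routes in $X$ through the blobs and the paths $J_e$. This gives three finite paths, called *legs*, that start at the tips $\sigma_\alpha(\eta)$. The legs are large and are at distance at least $\eta$ from $U_u$. The three unions of a stem with its leg are $\eta$-separated.

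Let $Y$ be a finite set containing all these legs, the sets $N_\eta(U_u)$, and the paths representing the edges of the cycles $C_e$. Apply Proposition 5.1 and translate our configuration by $g$. This preserves distances and largeness, so we omit $g$ from the notation.

**A sign for each triple.** Let $\alpha$ belong to a compatible triple at $u$, and define its *marker* by
$$A_\alpha=\sigma_\alpha[\eta/4,\eta/2].$$
Two large connected sets meet the marker. One is $\sigma_\alpha[\eta/2,\eta]$ together with its leg. The other is $\sigma_\alpha[0,\eta/4]\cup U_u$ together with another stem and leg of the triple. Their distance is at least $\eta/4>2s_1$, so every ball of radius $s_1$ misses one of them. Hence $A_\alpha$ is $s_1$-attached, and it is a source by Proposition 5.1(4). Write $\theta_\alpha=\theta_{A_\alpha}$.

The set $W=N_{\eta/2}(U_u)$ is a source containing all markers at $u$. By Lemma 6.1, the $\theta_\alpha$ agree on closed paths in $X_W$. Cochains that agree on closed paths differ by the coboundary of a vertex function. We can therefore choose cochains $w_\alpha$ on $X_{A_\alpha}$ that represent $\theta_\alpha$ and all coincide on $X_W$.

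Fix a base point in $U_u$. Let $\tau_\alpha$ run from it inside $U_u$ to $\sigma_\alpha(0)$, and then along the stem. For distinct $\alpha,\beta$ in a compatible triple, $\tau_\beta$ lies in $X_{A_\alpha}$. Define
$$\mu(\alpha,\beta)=w_\alpha(\tau_\beta)-w_\beta(\tau_\alpha),\qquad \varepsilon(\alpha,\beta,\gamma)=\mu(\alpha,\beta)+\mu(\beta,\gamma)+\mu(\gamma,\alpha).$$
The function $\varepsilon$ is alternating.

Number a compatible triple $1,2,3$. Suppose that each $\tau_i$ is continued inside $X_W$ to a common endpoint, giving a path $q_i$. The contributions of the continuations cancel, so
$$\varepsilon(1,2,3)=\sum_{i\in\mathbb Z/3}\theta_i\big(q_{i+1}q_{i-1}^{-1}\big).\tag{8.1}$$

**The sign is $\pm1$.** We first reroute the three legs into rays, in three rounds.

In round $i$, do nothing if the $i$th leg has already acquired a tail. Otherwise it is unchanged and hence large. By Proposition 5.1(4), it has a $\delta_0$-fan of nine rays ending in special columns. At most one of these rays meets $N_{2\eta}(U_u)$, because that set has diameter less than $\delta_0$. Apply Lemma 2.2, with $\lambda=\eta/3^i$, to the current triple and eight rays that miss this set. The $i$th leg meets all eight, so it acquires a tail.

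We obtain rays $S_1,S_2,S_3$ in $X_W$ that start at the tips and end in special columns. All new vertices are more than $5\eta/3$ from $U_u$. So the $S_i$ are at distance at least $\eta$ from $U_u$, and the sets $\sigma_i\cup S_i$ are $(\eta/27)$-separated. Note that $\eta/27>4K$. Renumber so that the column indices satisfy $j_1<j_2<j_3$.

For each $i$, choose a row far out across the nine columns $j_i-4,\dots,j_i+4$. These three blocks of columns are disjoint. Let $A_i'$ consist of this row and the part of $\sigma_iS_i$ from the start of the marker to the row. It is a source containing $A_i$. The nine column tails starting on the row form a $\delta_0$-fan from it.

Much further out, choose a row from column $j_1$ to column $j_3$. Let $q_i$ follow $\tau_i$, then $S_i$, and then this long row to a common vertex on column $j_2$.

The closed path $q_{i+1}q_{i-1}^{-1}$ lies in $X_{A_i'}$. By Lemma 6.1, we may compute its term in (8.1) with the fan from $A_i'$. For $i=1,3$, the path never comes within $K$ of that fan, so the term is $0$. For $i=2$, it comes within $K$ of the fan only along the long row, where it passes the nine rays in order. That term is $\pm1$. Hence $\varepsilon=\pm1$.

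**The rotations.** For compatible quadruples, the definition of $\varepsilon$ gives
$$\varepsilon(1,2,3)+\varepsilon(1,3,4)=\varepsilon(1,2,4)+\varepsilon(2,3,4).$$
All values are $\pm1$. So, for fixed $\alpha$, the relation $\varepsilon(\alpha,\beta,\gamma)=1$ between $\beta$ and $\gamma$ is transitive. It follows that $\varepsilon$ defines a cyclic order on each compatible set.

Order the major half-edges at $u$ by $\varepsilon$. Insert each minor half-edge into the gap prescribed by $\varepsilon$, and make all remaining choices arbitrarily. The rotation then agrees with $\varepsilon$ on every compatible triple.

**Distant chords do not alternate.** Let $e,e'\in E_0$ be distant. At any vertex $u$, the half-edges of $C_e\cup C_{e'}$ are compatible. Indeed, each one that is not major is minor and accounts for a different end of $e$ or $e'$ at distance less than $L$ from $u$ in $T$. There is at most one such end.

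The ends of $e,e'$ alternate exactly when the rotation system induced on $T+e+e'$ is not planar. It is planar if the two cycles are disjoint. Otherwise they meet in a path of $T$, and there are two cases.

*Case 1: the path has distinct ends $u,v$.* Then $C_e\cup C_{e'}$ consists of three internally disjoint $u$–$v$ paths. Realise them as paths $q_1,q_2,q_3$ between the base points, using the chosen paths $\tau$ at both ends.

The part of $q_i$ from its marker at $u$ to its marker at $v$, including both, is a source. Its distance from $q_{i+1}\cup q_{i-1}$ is at least $\eta/4$. By Lemma 6.1(3), the two markers give the same winding number to $q_{i+1}q_{i-1}^{-1}$.

Formula (8.1) at $v$ uses the reversed paths, so the signs at $u$ and $v$ are opposite. This is exactly the condition for the rotations to be planar.

*Case 2: the cycles meet only in $u$.* Let $1,2$ be the half-edges of $C_e$ at $u$, and let $3,4$ be those of $C_{e'}$. Realise the cycles as closed paths $z=\tau_1q\tau_2^{-1}$ and $z'=\tau_3q'\tau_4^{-1}$, with $q,q'$ in $X_W$. Expanding the definition of $\varepsilon$ gives
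$$\varepsilon(1,2,3)-\varepsilon(1,2,4)=(\theta_3-\theta_4)(z)+(\theta_2-\theta_1)(z').$$

The markers $A_3,A_4$ lie on a subpath of $z'$ at distance at least $\eta/4$ from $z$. So $\theta_3(z)=\theta_4(z)$ by Lemma 6.1(3). Likewise $\theta_1(z')=\theta_2(z')$. Hence $3$ and $4$ lie in the same gap between $1$ and $2$, and the rotations are again planar. ∎

### Proof of Theorem 1.1

By Lemmas 4.1 and 7.2, it suffices to show that $H$ is quasi-isometric to a planar graph.

Take the rotation system of Proposition 8.1. Place the countably many chord ends on a circle in the induced cyclic order, and draw the chords as straight segments. By choosing the points one at a time, we can ensure that no three segments pass through a common point.

Chords that cross are not distant. Since $H$ has bounded degree, Lemma 7.2 shows that each chord crosses boundedly many others, and that the ends of crossing chords are at bounded distance in $H$. Turning every crossing into a vertex therefore gives a graph $H'$ quasi-isometric to $H$.

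Every finite subgraph of $H'$ is planar. The relevant chords are drawn inside the circle. By the definition of the cyclic order, a finite subtree of $T$ can be drawn outside the circle and joined to their ends without crossings. Hence $H'$ is planar. ∎

## 9. The corollaries

MacManus proved that $X$ is accessible whenever it is quasi-isometric to a planar graph [M1, Theorem A]. He also proved that a finitely generated group is quasi-isometric to a planar graph exactly when it is virtually a free product of free and surface groups [M1, Corollary D]. Together with Theorem 1.1, these results give Corollaries 1.2 and 1.3.

*Proof of Corollary 1.4.* One direction is quasi-isometry invariance. For the other, suppose that $J$ is not an asymptotic minor of $X$. Then $X$ is accessible and quasi-isometric to a planar graph. This suffices if $J$ is nonplanar.

If $J$ is planar, it is a minor of the half-grid. By the result of [AH] quoted in the introduction, $X$ is then quasi-isometric to a tree. This suffices unless $J$ is a forest.

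A locally finite quasi-transitive graph that is quasi-isometric to a tree is quasi-isometric to a point, a line or the cubic tree. In each of these three graphs, every finite minor is an asymptotic minor. So the one that is quasi-isometric to $X$ has no $J$ minor. ∎
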